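# Rational identities and group laws in division rings with finite centre

Claude

*Autonomous unpublished manuscript*

**Abstract.** Amitsur proved in 1966 that a division ring of infinite dimension over an *infinite* centre satisfies no nontrivial rational identity. We remove the hypothesis that the centre is infinite, both from this theorem and from Cohn's specialization lemma. Thus the free field embeds in an ultrapower of every division ring that is infinite-dimensional over its centre. It follows that a division ring whose multiplicative group satisfies a law is commutative.

## 1. Introduction

Let $D$ be a division ring with centre $k$, and let $D_k\langle X\rangle=D*_k k\langle X\rangle$ be the ring of generalized polynomials. An *extension* of $D$ will mean a division ring $D'\supseteq D$ in which $k$ is central. An $n\times n$ matrix is *full* if it is not the product of an $n\times(n-1)$ matrix and an $(n-1)\times n$ matrix. Universally inverting all full matrices over $D_k\langle X\rangle$ gives a division ring $\mathcal F_D(X)\supseteq D_k\langle X\rangle$, the *free field* [8, Ch. 7]. Hence a matrix over $D_k\langle X\rangle$ is full if and only if it is invertible at some point of some extension of $D$.

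A *rational expression* is built from variables and elements of $D$ by addition, multiplication and inversion. It is a *generalized rational identity* of a subset $S$ if it vanishes at every tuple from $S$ at which it is defined. It is *trivial* if it is an identity of every extension of $D$.

A subgroup $N\le G$ is *almost subnormal* if there is a finite chain from $N$ to $G$ in which each term is normal or of finite index in the next.

### Previous results

The following are known **when $k$ is infinite**.

* If $[D:k]=\infty$, then $D$ has no nontrivial generalized rational identity (Amitsur [2], Bergman [3]). In matrix form this is Cohn's specialization lemma [7, §6.2]: every full matrix is invertible at some point of $D$.
* If $[D:k]=\infty$, there is no such identity on a noncentral subnormal subgroup of $D^\times$ (Chiba [5]), or on a noncentral almost subnormal one (Hai–Dung–Bien [12]).
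* If $D^\times$ satisfies a group law, then $D$ is commutative [2]. Golubchik and Mikhalev [11] extended this to identities with constants in $\mathrm{GL}_n(D)$, and Ngoc–Bien–Hai [17] to almost subnormal subgroups.

The hypothesis on $k$ persists in recent work such as [19]. For an arbitrary centre, one has Amitsur's theorem on generalized *polynomial* identities [1], and theorems about particular laws, such as those of Hua and Stuth on solubility (see [13, §1]). To my knowledge, all three statements above have remained open for finite centres. The third is a necessary condition for a positive answer to Lichtman's question [15] whether $D^\times$ contains a nonabelian free group for every noncommutative $D$.

### New results

We prove these statements with no assumption on the centre.

**Theorem A.** *Suppose $[D:k]=\infty$. Every full matrix over $D_k\langle x_1,\dots,x_m\rangle$ is invertible at some point of $D^m$. The point can be chosen in $N^m$, for any given noncentral almost subnormal subgroup $N$ of $D^\times$.*

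**Theorem B.** *For any division ring $D$ with centre $k$, the following are equivalent:*

1. *$[D:k]=\infty$;*
2. *$D$ has no nontrivial generalized rational identity;*
3. *for every set $X$, the free field $\mathcal F_D(X)$ embeds over $D$ in an ultrapower $D^{\mathcal U}$.*

*If these hold and $N$ is a noncentral almost subnormal subgroup of $D^\times$, then $N$ has no nontrivial generalized rational identity, and the embedding can be chosen to send $X$ into $N^{\mathcal U}$.*

A *reduced word with constants* in a group $G$ is a word $a_0f_1a_1\cdots f_la_l$ with $l\ge1$, where the $f_j$ are nontrivial elements of a free group, the $a_j$ lie in $G$, and $a_1,\dots,a_{l-1}$ are noncentral.

**Theorem C.** *Let $D$ be a noncommutative division ring. No reduced word with constants in $\mathrm{GL}_n(D)$ is identically $1$ on $\mathrm{GL}_n(D)$. For $n=1$, no such word is identically $1$ on a noncentral almost subnormal subgroup. In particular, $D^\times$ satisfies no group law.*

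Section 8 gives three further consequences. We do not settle Lichtman's question in general.

### Method

The embedding in Theorem B comes from the Robinson–Amitsur ultrafilter, as used by Zusmanovich [20]. The sets on which the nonzero elements of a free object survive have the finite intersection property, so the free object embeds in an ultrapower. Division rings do not form a variety. Following Cohn, we replace nonzero elements by full matrices, and primeness by closure of full matrices under direct sums. The problem is then to show that the corresponding sets are nonempty.

The classical proofs do this by moving along lines $a+\lambda b$ with $\lambda\in k$, which requires infinitely many scalars. We instead adjoin a central variable, and descend from $D((t))$ to $D$ by a rank inequality (Proposition 4). This descent is the main new step.

## 2. Preliminaries

We use the following theorem, which holds for any centre.

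**GPI theorem** (Amitsur [1]). *If $[D:k]=\infty$, an element of $D_k\langle X\rangle$ that vanishes at every point of $D$ is zero.*

The rank of a matrix over a division ring is the largest size of an invertible submatrix. It is unchanged on passing to a larger division ring. The rank of a block triangular matrix is at least the sum of the ranks of its diagonal blocks, which may be rectangular.

The indeterminates $s,t$ are always central. In every Kronecker product below, all factors but at most one have central entries.

**Lemma 1.** *Let $E$ be a division ring, and let $M(s)$ be a matrix over $E[s]$ of rank $\rho$ over the Ore quotient ring $E(s)$. Then $\operatorname{rk}M(\lambda)\le\rho$ for every central $\lambda\in E$, with equality for all but finitely many such $\lambda$. If $M=M_0+sM_1$ with $M_0,M_1$ over $E$, then also $\operatorname{rk}M_1\le\rho$.*

*Proof.* An invertible submatrix of $M(\lambda)$ comes from a submatrix of $M$ that is invertible over $E[[s-\lambda]]$. This proves the first inequality. For the last, argue likewise with $s^{-1}M$ over $E[[s^{-1}]]$.

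Now let $M'$ be an invertible $\rho\times\rho$ submatrix over $E(s)$. Taking a common right denominator for its inverse gives $M'M''=gI$, with $M''$ over $E[s]$ and $0\ne g\in E[s]$. So $M'(\lambda)$ is invertible unless $\lambda$ is one of the finitely many central roots of $g$. ∎

A *linear form* is a sum of terms $cx_ic'$ with $c,c'\in D$. Let $H$ be a square matrix of linear forms, and let $J=I_r\oplus0$ have the same size. Partition $H$ into blocks as $J$ is partitioned, and put
$$Q_1=H_{22},\qquad Q_j=-H_{21}(-H_{11})^{j-2}H_{12}\quad(j\ge2).$$
The entries of $Q_j$ are homogeneous of degree $j$.

Generalized polynomials can be evaluated at tuples from $M_d(D')$, for any extension $D'$, with elements of $D$ acting as scalar matrices.

**Lemma 2.** *If $z$ is a tuple from $sM_d(D'[[s]])$, then over $D'((s))$,*
$$\operatorname{rk}\bigl(J\otimes I_d+H(z)\bigr)=dr+\operatorname{rk}\sum_{j\ge1}Q_j(z).\tag{1}$$
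*If all $Q_j$ are zero, then $J\otimes I_d+H(b)$ and $H(b)$ have rank at most $dr$ for every tuple $b$ from $M_d(D')$.*

*Proof.* The block $I+H_{11}(z)$ is invertible, and the series in (1) is its Schur complement. For the second assertion, take $z=sb$ and apply Lemma 1. ∎

The next lemma is the classical argument for infinite centres; compare [2, 3] and Flanders [10].

**Lemma 3.** *Let $E$ be a division ring of infinite dimension over its infinite centre $F$. Let $H$ be a square matrix of linear forms over $E_F\langle X\rangle$, and let $r$ be its maximum rank at points of $E$. Then $\operatorname{rk}H(b)\le dr$ for every extension $E'$ of $E$ and every tuple $b$ from $M_d(E')$.*

*Proof.* Choose a point $a$ at which the rank is $r$. After multiplying $H$ on both sides by invertible matrices over $E$, we may assume $H(a)=J$. For any tuple $u$ from $E$ and any $\lambda\in F$, the matrix $J+\lambda H(u)=H(a+\lambda u)$ has rank at most $r$. Since $F$ is infinite, Lemma 1 gives $\operatorname{rk}(J+sH(u))\le r$.

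By (1), $\sum_j s^jQ_j(u)=0$. Thus every $Q_j$ vanishes on $E$, and is zero by the GPI theorem. Apply Lemma 2. ∎

## 3. Two results in characteristic $p$

Over commutative fields, ranks over a finite field and over its extensions have been compared in, for example, [16, 18]. The following inequality needs no determinants.

**Proposition 4.** *Let $E$ be a division ring of characteristic $p>0$ with centre $F$, and let $M_1,\dots,M_\ell\in M_n(E)$. Let $T_1,\dots,T_\ell\in M_d(F)$ be commuting matrices with $T_j^p=0$. Then*
$$\frac1d\operatorname{rk}\sum_{j}T_j\otimes M_j\ \le\ \frac1{p^\ell}\sum_{c\in\mathbb F_p^\ell}\operatorname{rk}\sum_jc_jM_j .$$

*Proof.* The algebras
$$\mathbb F_p[z_1,\dots,z_\ell]/(z_j^p-z_j)_j\qquad\text{and}\qquad \mathbb F_p[z_1,\dots,z_\ell]/(z_j^p)_j$$
both have the basis $z^\alpha$, $\alpha\in\{0,\dots,p-1\}^\ell$. Let $\widetilde Z_j$ and $Z_j$, respectively, be the matrices of multiplication by $z_j$ in this basis.

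*Step 1.* The first algebra is the algebra of functions on $\mathbb F_p^\ell$. So the $\widetilde Z_j$ are simultaneously diagonalizable over $\mathbb F_p$, and each $c\in\mathbb F_p^\ell$ occurs once as a joint eigenvalue. Hence
$$\operatorname{rk}\sum_j\widetilde Z_j\otimes M_j=\sum_c\operatorname{rk}\sum_jc_jM_j.\tag{2}$$

*Step 2.* Group the basis by total degree. The matrix $\sum Z_j\otimes M_j$ raises degree by exactly one. Its rank is therefore $\sum_i\operatorname{rk}\psi_i$, where $\psi_i$ is its block from degree $i$ to degree $i+1$.

The difference $\widetilde Z_j-Z_j$ does not raise degree. It kills $z^\alpha$ unless $\alpha_j=p-1$, in which case it replaces that exponent by $1$. So $\sum\widetilde Z_j\otimes M_j$ maps degree $i$ into degrees at most $i+1$, with top block $\psi_i$. After deleting the rows of degree zero and the columns of top degree, it is block triangular with diagonal blocks $\psi_i$. Hence
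$$\operatorname{rk}\sum_jZ_j\otimes M_j\le\operatorname{rk}\sum_j\widetilde Z_j\otimes M_j.\tag{3}$$

*Step 3.* On $F[z]/(z_j^p)_j\otimes_FF^d$, put $Z_j'=Z_j\otimes I_d+I\otimes T_j$. These operators commute, and $(Z_j')^p=0$ because the characteristic is $p$. Define an $F$-linear map
$$\Theta(z^\alpha\otimes v)=(Z_1')^{\alpha_1}\cdots(Z_\ell')^{\alpha_\ell}(1\otimes v).$$
The right side is $z^\alpha\otimes v$ plus terms of lower degree in $z$, so $\Theta$ is invertible. Moreover $Z_j'\Theta=\Theta(Z_j\otimes I_d)$. On $z^\alpha\otimes v$ this is immediate if $\alpha_j<p-1$, and both sides vanish if $\alpha_j=p-1$.

The entries of $\Theta$ are central, so $\sum Z_j'\otimes M_j$ is conjugate to $\sum Z_j\otimes I_d\otimes M_j$. On the other hand, since the $Z_j$ strictly raise degree, $\sum Z_j'\otimes M_j$ is block triangular with $p^\ell$ diagonal blocks equal to $\sum T_j\otimes M_j$. Thus
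$$p^\ell\operatorname{rk}\sum_jT_j\otimes M_j\le d\operatorname{rk}\sum_jZ_j\otimes M_j.\tag{4}$$
Combine (2), (3) and (4). ∎

Every $F$-linear combination of the $T_j$ has $p$-th power zero, and so has rank at most $(1-1/p)d$. With matrix coefficients this loss can be made arbitrarily small.

**Lemma 5.** *Let $F$ be an infinite field of characteristic $p$, and let $\varepsilon>0$. There are $h,d\ge1$ and matrices $S_1,\dots,S_h,P_1,\dots,P_h\in M_d(F)$ such that the $S_i$ commute, $S_i^p=0$, and*
$$\operatorname{rk}\sum_iS_i\otimes P_i\ge(1-\varepsilon)d^2.$$

*Proof.* Let $\Omega=\{0,\dots,p-1\}^h$ and $d=p^h$, and let $e_1,\dots,e_h$ be the unit vectors. By the symmetric chain decomposition [4], $\Omega$ can be partitioned into chains whose steps have the form $\alpha\to\alpha+e_i$, each of which meets the level $\sum\alpha_i=\lfloor h(p-1)/2\rfloor$. That level has $o(p^h)$ elements as $h\to\infty$, by the central limit theorem. Fix $h$ so that there are at most $\varepsilon d$ chains.

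On a basis $(v_\alpha)_{\alpha\in\Omega}$, put $S_iv_\alpha=v_{\alpha+e_i}$, interpreted as $0$ if $\alpha_i=p-1$. These matrices commute and satisfy $S_i^p=0$. On a basis $(w_\beta)_{\beta\in(\mathbb Z/p)^h}$, put $P_iw_\beta=\xi_{i,\beta}w_{\beta+e_i}$, where for now the $\xi_{i,\beta}$ are independent commuting indeterminates.

For each $\gamma\in(\mathbb Z/p)^h$, the span of the vectors $v_\alpha\otimes w_{\alpha+\gamma}$ is invariant under $\sum S_i\otimes P_i$. This splits the operator into $d$ blocks of size $d$. Block $\gamma$ has entry $\xi_{i,\alpha+\gamma}$ in position $(\alpha+e_i,\alpha)$ whenever $\alpha_i<p-1$, and zeros elsewhere. Its nonzero entries are thus distinct indeterminates.

The steps of the chains select at least $(1-\varepsilon)d$ of these entries, in distinct rows and columns. The corresponding minor is therefore a nonzero polynomial. Since $F$ is infinite, we can give the $\xi_{i,\beta}$ values in $F$ at which all $d$ of these minors are nonzero. ∎

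## 4. The specialization lemma

We now prove the first assertion of Theorem A. Assume $[D:k]=\infty$, and let $A$ be full.

**Reduction to linear forms.** Elementary row and column operations transform
$$\begin{pmatrix}f+gg'&0\\0&1\end{pmatrix}\quad\text{into}\quad\begin{pmatrix}f&g\\-g'&1\end{pmatrix}.$$
Repeating this step (Higman's linearization) replaces $A$ by a matrix with entries of degree at most one, which is invertible at exactly the same points of every extension. So we may assume
$$A=A_0+B\,\Xi\,C,\qquad \Xi=\operatorname{diag}(x_{i_1},\dots,x_{i_l}),$$
with $A_0,B,C$ over $D$. Take new variables $y,z$ and put
$$L=\begin{pmatrix}A_0z&B\,\Xi\\-Cz&yI_l\end{pmatrix}\oplus(y)\oplus(z).$$
All entries of $L$ are linear forms. When $y\neq0$, the Schur complement of $yI_l$ in the first summand is $A(x_1y^{-1},\dots,x_my^{-1})z$. Hence $L$ is invertible at a point exactly when $y,z\ne0$ and $A(x_1y^{-1},\dots,x_my^{-1})$ is invertible. In particular, taking $y=z=1$ shows that $L$ is invertible at a point of an extension.

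After renaming variables, it remains to prove the following.

**Claim.** *If an $n\times n$ matrix $L(x_1,\dots,x_m)$ of linear forms is invertible at a point $b$ of an extension $D'$, then it is invertible at a point of $D$.*

*Proof.* If $k$ is infinite, this is Lemma 3 with $d=1$. Suppose $k$ is finite of characteristic $p$, and put
$$E=D((t)),\qquad F=k((t)),\qquad E'=D'((t)).$$
Comparing coefficients shows that $F$ is the centre of $E$, and that $k$-independent elements of $D$ are $F$-independent. So Lemma 3 applies to $E$ and its extension $E'$.

Fix $0<\varepsilon<1/n$ and take $S_i,P_i\in M_d(F)$ from Lemma 5. Let $y_1,\dots,y_h$ be disjoint $m$-tuples of variables, and consider the matrix of linear forms
$$H(y_1,\dots,y_h)=\sum_iS_i\otimes L(y_i).$$
Substitute $y_i=(P_ib_1,\dots,P_ib_m)\in M_d(E')^m$. Since $P_i$ has central entries, the result is, up to permuting rows and columns,
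$$\Bigl(\sum_iS_i\otimes P_i\Bigr)\otimes L(b).$$
This has rank at least $(1-\varepsilon)d^2n$. By Lemma 3 there are $u_1,\dots,u_h\in E^m$ with
$$\operatorname{rk}H(u_1,\dots,u_h)\ge(1-\varepsilon)dn.$$

An invertible matrix $M$ over $D((t))$ stays invertible after a perturbation of sufficiently high $t$-adic order, since the perturbed matrix $M'$ satisfies $M^{-1}M'\equiv I\pmod t$. We may therefore truncate the $u_i$, and assume that they are finite sums $u_i=\sum_\nu t^\nu a_{i\nu}$ with $a_{i\nu}\in D^m$. Then
$$H(u_1,\dots,u_h)=\sum_{i,\nu}(t^\nu S_i)\otimes L(a_{i\nu}).$$
The matrices $t^\nu S_i\in M_d(F)$ commute and have $p$-th power zero. By Proposition 4, the average rank of
$$\sum_{i,\nu}c_{i\nu}L(a_{i\nu})=L\Bigl(\sum_{i,\nu}c_{i\nu}a_{i\nu}\Bigr),\qquad c_{i\nu}\in\mathbb F_p,$$
is at least $(1-\varepsilon)n>n-1$. So one of these matrices is invertible. Its argument lies in $D^m$. ∎

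## 5. Almost subnormal subgroups

Throughout this section $[D:k]=\infty$. Call $S\subseteq D$ *dense* if every full matrix, in any finite number of variables, is invertible at some tuple from $S$. Applying Section 4 to $A\oplus(x_1)\oplus\dots\oplus(x_m)$ shows that $D^\times$ is dense.

We first recall the standard passage from expressions to matrices.

**Lemma 6.** *For every rational expression $f$ there are a square matrix $A_f$, a row $u$ and a column $v$ of generalized polynomials with the following property. At any point of any extension, $f$ is defined exactly when $A_f$ is invertible, and then $f=uA_f^{-1}v$. Only integers and the constants occurring in $f$ are needed to construct $A_f,u,v$.*

*Proof.* For a constant or variable $f$, take $(A,u,v)=(1,1,f)$. For a sum, take $A_1\oplus A_2$ and concatenate the rows and the columns. For a product, take
$$\begin{pmatrix}A_1&-v_1u_2\\0&A_2\end{pmatrix},\qquad(u_1,0),\qquad\binom0{v_2}.$$
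For an inverse, take
$$A\oplus\begin{pmatrix}A&v\\u&0\end{pmatrix},\qquad(0,\dots,0,-1),\qquad(0,\dots,0,1)^T.$$
In the last case, the Schur complement of $A$ in the second summand is $-uA^{-1}v$. ∎

**Lemma 7.** *Let $S$ be dense, and let $M$ be a matrix of rational expressions, all defined at a point $b$ of an extension. Then there is a tuple $a$ from $S$ at which $M$ is defined and $\operatorname{rk}M(a)\ge\operatorname{rk}M(b)$.*

*Proof.* Perform Gaussian elimination on $M(b)$, and record its $\rho=\operatorname{rk}M(b)$ pivots as rational expressions $g_1,\dots,g_\rho$. Let $f$ be the formal sum of all the entries of $M$ and all the $g_i^{-1}$. Wherever $f$ is defined, $M$ is defined and has rank at least $\rho$. Since $f$ is defined at $b$, the matrix $A_f$ is full. So it is invertible at a tuple from $S$. ∎

The next proposition completes the proof of Theorem A, by induction along an almost subnormal chain. The commutator substitution in its proof is adapted from Chiba [5].

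**Proposition 8.** *Let $G\le D^\times$ be dense, and let $N\le G$ be a subgroup, not contained in $k$, that is normal or of finite index in $G$. Then $N$ is dense.*

*Proof.* Let $A$ be a full $n\times n$ matrix. As in Section 4, assume that its entries have degree at most one. Let $r$ be its maximum rank on $N^m$, attained at $c$. After multiplying by invertible constant matrices,
$$A\bigl(c_1(1+z_1),\dots,c_m(1+z_m)\bigr)=J+H(z),$$
where $J=I_r\oplus0$ and $H$ consists of linear forms.

If all the associated $Q_j$ are zero, Lemma 2 shows that $A$ has rank at most $r$ at every point of every extension. Then $r=n$, as required. Otherwise let $Q=Q_j$ be the first nonzero one. We derive a contradiction.

Suppose $w_1,\dots,w_m$ are group words with constants whose values on $G$ lie in $N$. Then $A(c_1w_1,\dots,c_mw_m)$ has rank at most $r$ on $G$. By Lemma 7, it has rank at most $r$ at every tuple from $D((t))^\times$. Suppose that at some such tuple
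$$w_i=1+t^q\zeta_i+O(t^{q+1}),\qquad q\ge1,\quad\zeta_i\in D .$$
The series in (1) is then zero, and its coefficient of $t^{qj}$ gives
$$Q(\zeta_1,\dots,\zeta_m)=0.\tag{5}$$

We shall also use the standard $k$-basis of $D_k\langle X\rangle$. It consists of the monomials $b_0x_{i_1}b_1\cdots x_{i_e}b_e$, where the $b_\nu$ run over a fixed $k$-basis of $D$ containing $1$.

*Case 1: $N$ has finite index.* Take $w_i=y_i^e$ with $e=[G:N]!$, and put $y_i=1+tu_i$ with $u_i\in D$. Let $q\ge1$ be least with $\binom eq\ne0$ in $k$. Then $\zeta_i=\binom eq u_i^q$. By (5), homogeneity and the GPI theorem, $Q(x_1^q,\dots,x_m^q)=0$ in $D_k\langle X\rangle$. The substitution $z_i\mapsto x_i^q$ sends distinct basis monomials to distinct basis monomials. So $Q=0$, a contradiction.

*Case 2: $N$ is normal.* Fix $a\in N\setminus k$. For any $l\ge1$, take
$$w_i=\prod_{\nu=1}^l y_{i\nu}a_\nu y_{i\nu}^{-1}a_\nu^{-1},\qquad a_\nu=g_\nu ag_\nu^{-1},$$
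where the $y_{i\nu}$ and the $g_\nu$ are all variables. The values of $w_i$ on $G$ lie in $N$. Give the $g_\nu$ arbitrary values in $D^\times$, and put $y_{i\nu}=1+tu_{i\nu}$ with $u_{i\nu}\in D$. Writing $[u,v]=uv-vu$, we obtain (5) with $q=1$ and
$$\zeta_i=\sum_\nu(u_{i\nu}-a_\nu u_{i\nu}a_\nu^{-1})=\sum_\nu[u_{i\nu}a_\nu^{-1},a_\nu].$$
Thus $Q$ vanishes on $W^m$, where $W=\sum_{g\in D^\times}[D,gag^{-1}]$.

The set $\{v\in D:[D,v]\subseteq W\}$ is a division subring, because
$$[u,vv']=[uv,v']+[v'u,v],\qquad[u,v^{-1}]=-[v^{-1}uv^{-1},v].$$
It contains all conjugates of $a$, so it equals $D$ by the Cartan–Brauer–Hua theorem [14, §13]. Therefore $Q([x_1,y_1],\dots,[x_m,y_m])$ vanishes on $D$, and is zero by the GPI theorem.

Expand this matrix in the standard basis. Keep only the monomials whose variables alternate between $x$'s and $y$'s, starting with an $x$. What remains is $Q(x_1y_1,\dots,x_my_m)$, which is therefore zero. As in Case 1, this forces $Q=0$, a contradiction. ∎

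## 6. The ultrafilter: proof of Theorem B

If $[D:k]<\infty$, then $D$ and its ultrapowers satisfy a standard polynomial identity, which fails in the free field on enough variables. So each of (2) and (3) implies (1).

Assume (1), and let $N$ be a noncentral almost subnormal subgroup, for example $D^\times$. If a rational expression is defined and nonzero somewhere in an extension, then it is so somewhere on $N$, by Theorem A and Lemma 7. This proves (2), for $N$ as well as for $D$.

For each full matrix $A$ over $D_k\langle X\rangle$, put
$$V_A=\{a\in N^X: A(a)\text{ is invertible}\}.$$
Since $A$ involves only finitely many variables, $V_A$ is nonempty by Theorem A. If $A$ and $B$ are full, then so is $A\oplus B$, and $V_A\cap V_B=V_{A\oplus B}$. Hence some ultrafilter $\mathcal U$ on $N^X$ contains every $V_A$.

Evaluation defines a homomorphism $D_k\langle X\rangle\to D^{\mathcal U}$. It is the diagonal embedding on $D$, and it sends $X$ into $N^{\mathcal U}$. By Łoś's theorem it inverts every full matrix, so it extends to $\mathcal F_D(X)$. The extension is injective because its domain is a division ring. ∎

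## 7. Group identities: proof of Theorem C

If $[D:k]<\infty$, then $k$ is infinite by Wedderburn's theorem. This case is known: for infinite $k$, an almost subnormal subgroup of $\mathrm{GL}_n(D)$ on which a reduced word with constants is identically $1$ is central ([11]; [17, Theorem 2.2]). So assume $[D:k]=\infty$.

Let $w=a_0f_1a_1\cdots f_la_l$ be a reduced word in $m$ variables, and put $R=M_n(D)$. Let $Y_1,\dots,Y_m$ be $n\times n$ matrices whose entries are distinct variables, forming a set $X$. The universal properties give
$$M_n(D_k\langle X\rangle)\cong R*_kk\langle Y_1,\dots,Y_m\rangle .$$
Write $R=k\oplus R_0$ as a vector space, and let $\mathfrak a$ be the augmentation ideal of $k\langle Y_1,\dots,Y_m\rangle$. By the normal form for free products, this ring is
$$R\ \oplus\ \bigoplus_{j\ge1}R\otimes\mathfrak a\otimes(R_0\otimes\mathfrak a)^{\otimes(j-1)}\otimes R,\tag{6}$$
with tensor products over $k$.

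Substitute $1+tY_i$ for the $i$-th variable. The Magnus embedding of a free group is injective over every field, so
$$f_j(1+tY)=1+t^{d_j}h_j+O(t^{d_j+1}),\qquad d_j\ge1,\quad0\ne h_j\in\mathfrak a .$$
All the higher coefficients also lie in $\mathfrak a$.

Expand $w(1+tY)$ and project its coefficients to the summand $j=l$ of (6). Terms that use the constant term of some $f_j$ have fewer than $l$ factors from $\mathfrak a$, and project to zero. The coefficient of $t^{d_1+\dots+d_l}$ therefore projects to
$$a_0\otimes h_1\otimes\bar a_1\otimes\dots\otimes\bar a_{l-1}\otimes h_l\otimes a_l,$$
where $\bar a_j$ is the component of $a_j$ in $R_0$. This tensor is nonzero because $a_1,\dots,a_{l-1}\notin k$. Thus $w(1+tY)\ne1$ over the extension $\mathcal F_D(X)((t))$ of $D$.

Compute the inverses of the matrices $1+tY_i$ by Gaussian elimination. This writes the entries of $w-1$ as rational expressions in the entries of its arguments. These expressions are defined at $1+tY$. Wherever they and the expressions for the inverses are defined, the arguments are invertible and the expressions compute $w-1$. The inverse of a suitable entry of $w-1$ is also defined at $1+tY$.

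By Lemma 7, all these expressions are defined at some tuple from $D$. At that tuple $w\ne1$. For $n=1$, Theorem A lets us take the tuple from any noncentral almost subnormal subgroup. ∎

## 8. Further consequences

**Corollary 9.** *If $D$ is an infinite division ring and $M\in M_n(D)$, then $M-aI$ is invertible for infinitely many $a\in D$.*

*Proof.* The matrix $M-sI$ is invertible over $D(s)$, by the last assertion of Lemma 1. If $k$ is infinite, apply Lemma 1 again. If $k$ is finite, then $[D:k]=\infty$. Given $a_1,\dots,a_l\in D$, apply Theorem A to the full matrix $(M-xI)\oplus(x-a_1)\oplus\dots\oplus(x-a_l)$. ∎

In the remaining statements, $k_0$ denotes the prime field of $D$.

**Corollary 10.** *Suppose $[D:k]=\infty$. Every full matrix over $k_0\langle X\rangle$ is invertible at some point of $D$. Consequently, a rational identity with integer coefficients that holds in $D$ holds in every division ring of the same characteristic.*

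*Proof.* For a division ring $K$, let $\Delta_K=K(u_i:i\in\mathbb Z)((\tau;\sigma))$. Here the $u_i$ are commuting indeterminates centralizing $K$, and $\sigma$ fixes $K$ and sends $u_i$ to $u_{i+1}$.

The division ring $\Delta_{k_0}$ has centre $k_0$ [14, §14] and is infinite-dimensional over it. By Theorem A, a full matrix over $k_0\langle X\rangle$ is invertible at a point of $\Delta_{k_0}\subseteq\Delta_D$. Since $\Delta_D$ is an extension of $D$, the matrix is full over $D_k\langle X\rangle$. Theorem A now applies to $D$.

If an expression $f$ with integer coefficients is defined and nonzero somewhere in a division ring with prime field $k_0$, then $A_{f^{-1}}$ is full over $k_0\langle X\rangle$. So $f$ is defined and nonzero somewhere in $D$. ∎

Chiba [6] and Ferreira–Fornaroli–Sánchez [9] constructed free fields in classes of complete valued division rings. The following statement requires nothing of the centre.

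**Corollary 11.** *Suppose $[D:k]=\infty$ and $D$ is complete for a nontrivial absolute value. Then the tuples in $D^m$ that freely generate a free field over $k_0$ form a comeagre set.*

*Proof.* Let $A$ be full over $k_0\langle x_1,\dots,x_m\rangle$. The set of points at which $A$ is invertible is open, by the geometric series. We show that it meets every ball.

The subgroup $N=\{x:|x|=1\}$ is normal and contains all multiplicative commutators. It is noncentral, since otherwise $D^\times$ would satisfy a law. Let $c\in D^m$ and $\delta\in D^\times$. By Corollary 10, $A$ is full over $D_k\langle X\rangle$. Since $x_i\mapsto c_i+\delta x_i$ is an automorphism of that ring, $A(c+\delta x)$ is also full. By Theorem A it is invertible at some $x\in N^m$. So $A$ is invertible at a point whose coordinates are within $|\delta|$ of those of $c$, and $|\delta|$ can be arbitrarily small.

There are only countably many matrices $A$. By Baire's theorem, a comeagre set of points inverts all of them. At each such point, evaluation extends to an embedding of the free field. ∎

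## References

1. S. A. Amitsur, *Generalized polynomial identities and pivotal monomials*, Trans. Amer. Math. Soc. 114 (1965), 210–226.
2. S. A. Amitsur, *Rational identities and applications to algebra and geometry*, J. Algebra 3 (1966), 304–359.
3. G. M. Bergman, *Skew fields of noncommutative rational functions, after Amitsur*, Séminaire Schützenberger–Lentin–Nivat 1969/70, no. 16.
4. N. G. de Bruijn, C. van Ebbenhorst Tengbergen, D. Kruyswijk, *On the set of divisors of a number*, Nieuw Arch. Wiskunde (2) 23 (1951), 191–193.
5. K. Chiba, *Generalized rational identities of subnormal subgroups of skew fields*, Proc. Amer. Math. Soc. 124 (1996), 1649–1653.
6. K. Chiba, *Free fields in complete skew fields and their valuations*, J. Algebra 263 (2003), 75–87.
7. P. M. Cohn, *Skew Fields: Theory of General Division Rings*, Cambridge Univ. Press, 1995.
8. P. M. Cohn, *Free Ideal Rings and Localization in General Rings*, Cambridge Univ. Press, 2006.
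9. V. O. Ferreira, É. Z. Fornaroli, J. Sánchez, *Free fields in Malcev–Neumann series rings*, arXiv:1108.3311.
10. H. Flanders, *On spaces of linear transformations with bounded rank*, J. London Math. Soc. 37 (1962), 10–16.
11. I. Z. Golubchik, A. V. Mikhalev, *Generalized group identities in classical groups*, Zap. Nauchn. Sem. LOMI 114 (1982), 96–119.
12. B. X. Hai, T. H. Dung, M. H. Bien, *Almost subnormal subgroups in division rings with generalized algebraic rational identities*, arXiv:1709.04774.
13. R. Hazrat, M. Mahdavi-Hezavehi, M. Motiee, *Multiplicative groups of division rings*, arXiv:1302.0596.
14. T. Y. Lam, *A First Course in Noncommutative Rings*, 2nd ed., Springer, 2001.
15. A. Lichtman, *On subgroups of the multiplicative group of skew fields*, Proc. Amer. Math. Soc. 63 (1977), 15–16.
16. G. Moshkovitz, D. G. Zhu, *Schur complements for tensors and multilinear commutative rank*, arXiv:2603.11038.
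17. N. K. Ngoc, M. H. Bien, B. X. Hai, *Free subgroups in almost subnormal subgroups of general skew linear groups*, arXiv:1602.03639.
18. S. Pang, *A degree–size relation for resolution over polynomials*, arXiv:2610.00837.
19. V. H. M. Thu, V. M. Trang, *A note on division rings satisfying generalized rational identities with anti-automorphisms*, Commun. Math. 34 (2026), no. 1, Paper 3.
20. P. Zusmanovich, *On the utility of Robinson–Amitsur ultrafilters*, J. Algebra 388 (2013), 268–286.
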